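\documentclass[a4paper,UKenglish]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{amsmath,amssymb}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\To}{\Rightarrow}

\title{Polynomial Algorithms for Hamiltonian and Longest Linkages in Semicomplete Digraphs}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Hamiltonian and Longest Linkages in Semicomplete Digraphs}
\authorrunning{Claude}
\Copyright{Claude}

\begin{document}
\maketitle

\begin{abstract}
We consider spanning path and cycle problems in semicomplete digraphs, that is, digraphs with at least one arc between any two vertices. Our starting point is a recent idea of Marin, Raymond and Watrigant for geometric intersection graphs: a Hamiltonian-linked set of vertices may be treated as a clique. We show that in a semicomplete digraph such sets can be completed into cliques exhaustively, even when they overlap, and that the resulting digraph is very structured.

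As a first application we prove that, for every fixed $k$, one can decide in polynomial time whether a semicomplete digraph has a Hamiltonian cycle through $k$ prescribed arcs. This confirms a conjecture of Bang-Jensen, Manoussakis and Thomassen [J.~Algorithms 1992], who solved the case $k=1$.

More generally, we find in polynomial time $k$ vertex-disjoint paths with prescribed ends that cover a vertex set of maximum weight. This extends the disjoint paths theorem of Chudnovsky, Scott and Seymour [Adv.\ Math.\ 2015]. The case of one path and unit weights answers the question of Bang-Jensen and Gutin on computing a longest $(x,y)$-path.
\end{abstract}

\section{Introduction}

A digraph is \emph{semicomplete} if any two of its vertices are joined by at least one arc, and it is a \emph{tournament} if they are joined by exactly one. Without side constraints, Hamiltonicity is easy in this class: a Hamiltonian path always exists~\cite{redei}, and a Hamiltonian cycle exists exactly when the digraph is strongly connected~\cite{camion}. The situation changes once the ends of the paths are prescribed. Given distinct \emph{terminals} $s_1,t_1,\dots,s_k,t_k$, a \emph{linkage} is a family of vertex-disjoint directed paths $P_1,\dots,P_k$, where $P_i$ goes from $s_i$ to $t_i$. This paper is about linkages that cover all the vertices, or as many as possible.

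Building on work of Thomassen~\cite{thomassen80}, Bang-Jensen, Manoussakis and Thomassen~\cite{bmt} gave in 1992 a polynomial algorithm that finds a Hamiltonian path from $x$ to $y$ in a semicomplete digraph, and hence a Hamiltonian cycle through one prescribed arc. They conjectured that the problem stays polynomial for any fixed number $k$ of prescribed arcs (see also~\cite{bg,bh}). To our knowledge, this has remained open for every $k\geqslant 2$, even in tournaments. The two closest results are the following.
\begin{enumerate}
\item If the connectivity of a tournament is large enough in terms of $k$, then a spanning linkage always exists (Thomassen~\cite{thomassen84}).
\item If the linkage need not be spanning, then it can be found in polynomial time. This was proved for $k=2$ by Bang-Jensen and Thomassen~\cite{bt}, and for every fixed $k$ by Chudnovsky, Scott and Seymour~\cite{css}.
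\end{enumerate}
The algorithm of~\cite{css} exploits the fact that a linkage with as few vertices as possible has no shortcut. A spanning linkage may have many shortcuts, and taking one of them uncovers vertices that then have to be covered elsewhere.

To get around this, we use an idea from a different area. In their work on Hamiltonicity of geometric intersection graphs, Marin, Raymond and Watrigant~\cite{mrw} partition the vertices into cliques and \emph{Hamiltonian-linked} sets, a notion studied in~\cite{fomin}. They add all missing edges inside each part, solve the problem in the completed graph, and then reroute the solution to avoid the added edges. The rerouting works because each part is adjacent to few other parts, and so needs few visits. A semicomplete digraph has no such sparsity. We show that the number of visits can be bounded by merging paths instead. This argument needs no partition, so we can keep completing overlapping linked sets for as long as we find any. In the resulting \emph{saturated} digraph, every vertex set has a dominating subset of constant size, which is what allows us to take shortcuts without losing vertices.

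This leads to a proof of the conjecture.

\begin{theorem}\label{thm:main1}
For every fixed $k$, there is a polynomial-time algorithm that, given a semicomplete digraph and $k$ of its arcs, finds a Hamiltonian cycle containing these arcs or reports that none exists.
\end{theorem}

The method is not limited to spanning structures. The algorithm of~\cite{bmt} does not find a longest path from $x$ to $y$ when no Hamiltonian one exists, and the complexity of that problem is an open question of Bang-Jensen and Gutin (see~\cite{bg,bh}). We solve a common generalization of the two problems. In \textsc{Max $k$-Linkage}, the input is a digraph, $2k$ distinct terminals and a nonnegative integer weight $w(v)$ for each vertex $v$. The task is to find a linkage whose vertex set has maximum total weight, or to report that there is no linkage.

\begin{theorem}\label{thm:main2}
For every fixed $k$, \textsc{Max $k$-Linkage} can be solved in polynomial time on semicomplete digraphs. In particular, a longest path from $x$ to $y$ can be found in polynomial time.
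\end{theorem}

For the proof, we represent an optimal solution by a smallest linkage into which all its other vertices can be inserted. In a saturated digraph, such a linkage can be swept by a chain of vertex sets, each described by a constant number of vertices, and the chain can be found by dynamic programming. One step, the interleaving in Lemma~\ref{lem:order}, adapts an argument of~\cite{css}. Theorem~\ref{thm:main2} also yields longest cycles in digraphs that are a bounded number of vertices away from being semicomplete (Corollary~\ref{cor:near}). This covers Hamiltonian cycles that \emph{avoid} $k$ prescribed arcs, which were studied in~\cite{bgy}.

\section{Preliminaries}

\subsection{Digraphs}

Digraphs are finite, with no loops or parallel arcs, but they may contain both $xy$ and $yx$. We write $V$ for the vertex set and $n=|V|$. We write $x\to y$ if $xy$ is an arc. The in- and out-neighborhoods of $v$ are $N^-(v)$ and $N^+(v)$, and $N^-[v]=N^-(v)\cup\{v\}$. For $S\subseteq V$, we let $N_c^+(S)$ be the set of vertices with at least $c$ in-neighbors in $S$. For a set $F$ of arcs, $V(F)$ is the set of their ends.

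For disjoint sets $X$ and $Y$, we write $X\To Y$ if $x\to y$ for all $x\in X$ and $y\in Y$. Arcs from $Y$ to $X$ may be present as well. A \emph{clique} is a set in which any two vertices are joined by arcs in both directions. Paths and cycles are directed, and $P[x,y]$ is the subpath of $P$ from $x$ to $y$.

The number $k\geqslant1$ is fixed throughout, and a \emph{constant} is a number depending only on $k$. All linkages that appear in one argument have the same terminals.

\subsection{Ramsey Numbers and Nets}

We use the following form of the bipartite Ramsey theorem.

\begin{lemma}[see~\cite{grs}]\label{lem:ramsey}
For every $m$ there is $R(m)\geqslant 2m$ such that any two disjoint sets $X,Y$ of at least $R(m)$ vertices in a semicomplete digraph have $m$-subsets $X'\subseteq X$ and $Y'\subseteq Y$ with $X'\To Y'$ or $Y'\To X'$.
\end{lemma}

A family of sets \emph{shatters} a set $A$ if every subset of $A$ is the intersection of $A$ with a member of the family. The largest size of a shattered set is the \emph{VC-dimension} of the family. The next two results are used only in the appendix.

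\begin{theorem}[Haussler and Welzl~\cite{hw}]\label{thm:net}
For every $d$ there is $f(d)$ such that the following holds. For any probability distribution on a finite set $U$ and any family of subsets of $U$ with VC-dimension at most $d$, some set of at most $f(d)$ elements of $U$ meets every member of probability at least $1/2$.
\end{theorem}

\begin{lemma}[Fisher and Ryan~\cite{fr}]\label{lem:fr}
Every tournament has a probability distribution $p$ on its vertices with $p(N^-(v))\geqslant p(N^+(v))$, and hence $p(N^-[v])\geqslant 1/2$, for every vertex $v$.
\end{lemma}

\subsection{Hamiltonicity and Insertion}

A digraph is \emph{Hamiltonian-$\lambda$-linked} if the following holds for all $1\leqslant m\leqslant\lambda$. Whenever the sets $\{a_1,b_1\},\dots,\{a_m,b_m\}$ are pairwise disjoint and $a_1\neq b_1$, there are disjoint paths from $a_j$ to $b_j$ ($1\leqslant j\leqslant m$) that together cover all vertices. For $j\geqslant2$ we allow $a_j=b_j$, in which case the path is a single vertex.

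The following two facts are standard. We include their short proofs.

\begin{lemma}\label{lem:merge}
Let $E$ and $E'$ be disjoint paths of a semicomplete digraph, with first vertices $e$ and $e'$. If $e\to e'$, then some path with vertex set $V(E)\cup V(E')$ starts at $e$ and ends at the last vertex of $E$ or of $E'$.
\end{lemma}

\begin{proof}
If $E$ is a single vertex, concatenate the paths. Otherwise, merge $E-e$ and $E'$ by induction on the total size, exchanging their roles if necessary. The merged path starts at $e'$ or at the second vertex of $E$, so we can put $e$ in front of it.
\end{proof}

\begin{lemma}\label{lem:insert}
Let $P$ be a path of a semicomplete digraph, let $x$ precede $y$ on $P$, and let $v\notin V(P)$ satisfy $x\to v\to y$. Then $P[x,y]$ has an arc $x'y'$ with $x'\to v\to y'$.
\end{lemma}

\begin{proof}
Let $x'$ be the last in-neighbor of $v$ on $P[x,y]-y$, and let $y'$ be its successor. Either $y'=y$ or $y'$ is not an in-neighbor of $v$. In both cases $v\to y'$.
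\end{proof}

Replacing $x'y'$ by $x'vy'$ is called \emph{inserting} $v$ between $x$ and $y$.

\begin{definition}[Pool and closure]
The \emph{pool} of an arc $xy$ is the set $N^+(x)\cap N^-(y)$. The \emph{closure} $\cl(F)$ of a set $F$ of arcs is the union of $V(F)$ and the pools of the arcs of $F$. The closure $\cl(L)$ of a linkage $L$ is the closure of its arc set.
\end{definition}

\begin{remark}\label{rem:closure}
Insertions do not change the order of the vertices already on a path. So, for a linkage $L$ of a semicomplete digraph, Lemma~\ref{lem:insert} has the following consequences.
\begin{itemize}
\item Any set of vertices of $\cl(L)\setminus V(L)$ can be inserted one by one, each between the ends of any chosen arc of $L$ whose pool contains it. In particular, a linkage with vertex set $\cl(L)$ can be computed in polynomial time.
\item If $L'$ is obtained from $L$ by insertions, then $\cl(L)\subseteq\cl(L')$.
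\end{itemize}
Thus \textsc{Max $k$-Linkage} amounts to maximizing $w(\cl(L))$.
\end{remark}

\section{From Linked Sets to Cliques}

In this section we add arcs to the input without changing the optimum, and derive the two properties of the new digraph that the algorithm needs. Set
\[
\lambda=3k+3\qquad\text{and}\qquad g=3\lambda+1 .
\]

\subsection{Saturation}

\begin{definition}[Saturated digraph]
A \emph{thick triangle} is a set $A_0\cup A_1\cup A_2$, where $A_0,A_1,A_2$ are disjoint sets of $g$ vertices each and $A_0\To A_1\To A_2\To A_0$. A digraph is \emph{saturated} if it is semicomplete and all its thick triangles are cliques.
\end{definition}

\begin{theorem}\label{thm:saturation}
Given a semicomplete digraph $D$, one can compute in polynomial time a digraph $D^\times$ such that:
\begin{itemize}
\item $D^\times$ is saturated and is obtained from $D$ by adding arcs;
\item any linkage $L^\times$ of $D^\times$ can be turned in polynomial time into a linkage $L$ of $D$ with $V(L)\supseteq V(L^\times)$.
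\end{itemize}
\end{theorem}

\begin{proof}
We first show that thick triangles are linked, and that a path needs to enter a clique only a few times.

\begin{claim}\label{cl:linked}
Every thick triangle induces a Hamiltonian-$\lambda$-linked digraph.
\end{claim}

\begin{claimproof}
For each $j$ with $a_j\ne b_j$, choose a path from $a_j$ to $b_j$ that follows the cyclic order of $A_0,A_1,A_2$ and has at most one internal vertex in each $A_i$. The ends and internal vertices take up at most $3\lambda<g$ vertices of each $A_i$. So the paths can be chosen disjoint from each other and from the one-vertex paths, and a nonempty part of each $A_i$ remains unused. Let $H_i$ be a Hamiltonian path of that part~\cite{redei}. We may assume $a_1\in A_0$, so that its successor is in $A_1$. Place $H_1H_2H_0$ immediately after $a_1$.
\end{claimproof}

A \emph{visit} of a path to a set $A$ is a maximal subpath with all its vertices in $A$.

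\begin{claim}\label{cl:visits}
Let $A$ be a clique and $P$ a path of a semicomplete digraph. There is a path $P'$ with the same first and last vertex as $P$, with at most three visits to $A$, and with $V(P)\setminus A\subseteq V(P')\subseteq V(P)$.
\end{claim}

\begin{claimproof}
Suppose that $P$ has at least four visits. We show how to decrease their number. Let $E_1,E_2,E_3$ be the subpaths outside $A$ that separate four consecutive visits. Let $e_i$ be the first vertex of $E_i$, and let $p_i,q_i\in A$ be the vertices just before and just after $E_i$. Note that $p_i=q_j$ is possible only if $i=j+1$.

We look for indices $\alpha<\beta$ and a path $F$ with vertex set $V(E_\alpha)\cup\dots\cup V(E_\beta)$ that starts where $E_i$ starts and ends where $E_j$ ends, for some $i,j\in[\alpha,\beta]$ with $i\ne j+1$. If $e_\alpha\to e_{\alpha+1}$ for some $\alpha\in\{1,2\}$, then Lemma~\ref{lem:merge} gives such a path with $\beta=\alpha+1$ and $i=\alpha$. Otherwise $e_3\to e_2\to e_1$. Merge $E_2$ and $E_1$ into a path starting at $e_2$. If it ends where $E_2$ ends, we are done with $i=j=2$. If not, it ends where $E_1$ ends, and merging $E_3$ with it gives a path with $i=3$ and $j\in\{1,3\}$.

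Replace $P[p_\alpha,q_\beta]$ by $p_\alpha\,p_i\,F\,q_j\,q_\beta$, listing $p_\alpha$ only once if $i=\alpha$, and $q_\beta$ only once if $j=\beta$. The listed vertices are distinct and $A$ is a clique, so the result is a path. It has fewer visits, and only vertices of $A$ have been dropped.
\end{claimproof}

Let $A$ be a thick triangle of $D$, and let $D'$ be obtained by making $A$ a clique. Following~\cite{mrw}, we call the new arcs \emph{red}. Consider a linkage $L'$ of $D'$ that uses a red arc $e$. Deleting $e$ leaves $k+1$ disjoint paths. Apply Claim~\ref{cl:visits} to each of them and put $e$ back. We obtain a linkage of $D'$ that covers $V(L')\setminus A$ and has at most $\lambda$ visits to $A$ in total. The visit containing $e$ has distinct ends. By Claim~\ref{cl:linked}, the visits can be replaced by disjoint paths of $D[A]$ that have the same ends and cover $A$. Every red arc of the linkage lies in a visit, so the result is a linkage of $D$, and it covers $V(L')$.

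To construct $D^\times$, search the current digraph by brute force for a thick triangle that is not a clique, make it a clique, and repeat. There are at most $n^2$ rounds. A linkage of $D^\times$ is converted by undoing the rounds in reverse order, as in the previous paragraph. All the arguments above take polynomial time.
\end{proof}

\subsection{Properties of Saturated Digraphs}

The first property is that the relation $\To$ is transitive, up to passing to subsets.

\begin{lemma}\label{lem:chain}
For all $\ell\geqslant2$ and $m\geqslant g$ there is $T(\ell,m)\geqslant m$ such that the following holds. If $A_1\To A_2\To\dots\To A_\ell$ are pairwise disjoint sets of at least $T(\ell,m)$ vertices in a saturated digraph, then there are $m$-sets $X\subseteq A_1$ and $Y\subseteq A_\ell$ with $X\To Y$.
\end{lemma}

\begin{proof}
Put $T(2,m)=m$ and $T(\ell,m)=R(T(\ell-1,m))$. Let $\ell\geqslant3$. Lemma~\ref{lem:ramsey} gives $X\subseteq A_1$ and $Z\subseteq A_3$ of size $T(\ell-1,m)\geqslant g$ with $X\To Z$ or $Z\To X$. In the second case, any $x\in X$ and $z\in Z$ lie in a common thick triangle inside $X\cup A_2\cup Z$, so $X\To Z$ holds as well. Apply induction to the sequence $X,Z,A_4,\dots,A_\ell$.
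\end{proof}

The second property fails in general tournaments, where dominating sets may need logarithmic size. Its proof follows the VC-dimension approach of~\cite{abkkw,cklst} and is given in Appendix~\ref{sec:dom}.

\begin{lemma}\label{lem:dom}
There is a constant $\gamma$ such that every vertex set $U$ of a saturated digraph has a subset $S$ of size at most $\gamma$ in which each vertex of $U\setminus S$ has both an in-neighbor and an out-neighbor.
\end{lemma}

\section{A Polynomial Algorithm for \textsc{Max $k$-Linkage}}

We now prove Theorems~\ref{thm:main1} and~\ref{thm:main2}. We first study linkages that are as small as possible for their closure. We then show that they can be swept by sets with short descriptions, and finally search for such a sweep. In Sections~\ref{sec:tight} and~\ref{sec:sweep}, the digraph is saturated.

\subsection{Tight Linkages}\label{sec:tight}

\begin{definition}[Tight linkage]
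A linkage $L$ is \emph{tight} if no linkage $L'$ with $\cl(L')\supseteq\cl(L)$ has fewer vertices than $L$.
\end{definition}

An \emph{$m$-jump} in a sequence of distinct vertices, such as a path, is a pair $(X,Y)$ of $m$-sets of its vertices such that $X\To Y$ and all of $X$ precedes all of $Y$.

A \emph{shortcut} of a linkage $L$ consists of a subpath $P[x,y]$ of one of its paths and a replacement with fewer vertices. The replacement is either the arc $xy$ or a path $xvy$ with $v\notin V(L)$. Shortcuts are \emph{disjoint} if their subpaths are vertex-disjoint and their middle vertices $v$, where present, are distinct.

A tight linkage can have many shortcuts. The key point is that a jump can only pass over a few of them. Let $\rho=4g+3\gamma$.

\begin{lemma}\label{lem:shortcut}
Let $L$ be a tight linkage, and let $L'$ be obtained from $L$ by inserting at most $g$ vertices. If $(X,Y)$ is a $g$-jump in a path $P$ of $L'$, then $L'$ has at most $\rho$ disjoint shortcuts whose subpaths lie on $P$ strictly between $X$ and $Y$.
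\end{lemma}

\begin{proof}
Consider $r$ such shortcuts. Let $M$ be the subpath of $P$ strictly between the last vertex of $X$ and the first vertex of $Y$, and let
\[
U=V(M)\cup\bigl(\cl(M)\setminus V(L')\bigr),
\]
where $\cl(M)$ is the closure of the arc set of $M$. Let $S_0\subseteq U$ be given by Lemma~\ref{lem:dom}. Let $S_1$ be the set of vertices of $U$ with no in-neighbor in $X$ and no out-neighbor in $Y$. Then $X\To Y\To S_1\To X$ and there is no arc from $X$ to $S_1$, so saturation gives $|S_1|<g$. Put $S=S_0\cup S_1$.

Insert the vertices of $S\setminus V(M)$ into $M$. Discard every shortcut whose subpath now contains a vertex of $S$, or whose middle vertex is in $S$. At most $2|S|$ shortcuts are discarded. Perform all the others, and let $L^*$ be the resulting linkage. One of its paths contains $X$, then $S$, then $Y$, and
\begin{equation}\label{eq:size}
|V(L^*)|\leqslant |V(L)|+g+|S|-(r-2|S|).
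\end{equation}

We check that $\cl(L')\subseteq\cl(L^*)$. Let $u\in\cl(L')\setminus V(L^*)$. Suppose first that $u\notin U$. Only vertices of $M$ were removed, so $u\notin V(L')$. Hence $u$ is in the pool of an arc of $L'$ outside $M$, and that arc is still in $L^*$. Suppose now that $u\in U$. As $u\notin S_0$, it has both an in-neighbor and an out-neighbor in $S$. As $u\notin S_1$, it has an in-neighbor in $X$ or an out-neighbor in $Y$. Either way, an in-neighbor of $u$ precedes an out-neighbor of $u$ on a path of $L^*$, and $u\in\cl(L^*)$ by Lemma~\ref{lem:insert}.

By Remark~\ref{rem:closure} we get $\cl(L)\subseteq\cl(L^*)$, so $|V(L^*)|\geqslant|V(L)|$ by tightness. Now~\eqref{eq:size} gives $r\leqslant g+3|S|\leqslant\rho$.
\end{proof}

We deduce that, seen from outside the linkage, any set of its vertices is represented by a few of them. Let $\mu=k(2g+4\rho+4)$.

\begin{lemma}\label{lem:rep}
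Let $L$ be a tight linkage, $Q\subseteq V(L)$ and $c\geqslant1$. There is $S\subseteq Q$ with $|S|\leqslant c\mu$ such that every vertex outside $V(L)$ with an in-neighbor in $Q\setminus S$ has at least $c$ in-neighbors in $S$. The same holds with out-neighbors in place of in-neighbors.
\end{lemma}

\begin{proof}
Reversing all arcs and paths preserves saturation and tightness, so we only treat in-neighbors.

\begin{claim}\label{cl:matching}
There are no $x_1,\dots,x_\mu\in V(L)$ and $v_1,\dots,v_\mu\notin V(L)$ such that $x_i\to v_j$ holds exactly when $i=j$.
\end{claim}

\begin{claimproof}
Otherwise we may assume that $x_1,\dots,x_m$ occur in this order on one path, where $m=2g+4\rho+4$. We have $v_i\to x_j$ for all $i\ne j$. For $i\leqslant g$, insert $v_i$ between $x_i$ and $x_{i+1}$. Then $\{v_1,\dots,v_g\}$ and $\{x_{m-g+1},\dots,x_m\}$ form a $g$-jump. The paths $x_iv_ix_{i+3}$ for $i=g+1,g+5,\dots,g+4\rho+1$ give $\rho+1$ disjoint shortcuts between these two sets, contradicting Lemma~\ref{lem:shortcut}.
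\end{claimproof}

The rest is a standard argument for cuts without large induced matchings~\cite{bv}. For $i=1,\dots,c$, let $Q_i=Q\setminus(S_1\cup\dots\cup S_{i-1})$, and let $S_i$ be a minimal subset of $Q_i$ that has the same out-neighbors outside $V(L)$ as $Q_i$. By minimality, each vertex of $S_i$ has an out-neighbor outside $V(L)$ that no other vertex of $S_i$ has. So $|S_i|<\mu$ by Claim~\ref{cl:matching}. Let $S=S_1\cup\dots\cup S_c$. A vertex outside $V(L)$ with an in-neighbor in $Q\setminus S$ has one in each of the disjoint sets $S_i$.
\end{proof}

Next we reorder the vertices of the linkage so that all large jumps disappear. The new order need not agree with the order along the paths.

\begin{lemma}\label{lem:order}
There is a constant $b\geqslant g$ such that the vertices of any tight linkage $L$ have an ordering with no $b$-jump.
\end{lemma}

\begin{proof}
Let $\nu=k(\rho+2)$.

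\begin{claim}\label{cl:classes}
$V(L)$ can be partitioned into $\nu$ sequences $C_1,\dots,C_\nu$, possibly empty, none of which has a $(g+1)$-jump.
\end{claim}

\begin{claimproof}
A \emph{chord} of a path is an arc from one of its vertices to a later one that is not its successor. Scan each path of $L$ and cut it into subpaths, called \emph{runs}, ending the current run as soon as it has a chord. Every run, except possibly the last one of each path, contains a shortcut. All chords of a run end at its last vertex, so a run has no $2$-jump.

Number the runs of each path consecutively. For each path and each residue modulo $\rho+2$, form a sequence by concatenating the runs with that residue, in path order.

Suppose that one of these sequences has a $(g+1)$-jump $(X,Y)$, and let $J$ be the run containing the last vertex of $X$. Then $|J\cap X|\leqslant1$ or $|J\cap Y|\leqslant1$. In the first case, the $\rho+1$ runs just before $J$ on the path lie between the first $g$ vertices of $X$ and the set $Y$. In the second case, the $\rho+1$ runs just after $J$ lie between $X$ and the last $g$ vertices of $Y$. Both cases contradict Lemma~\ref{lem:shortcut} with $L'=L$.
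\end{claimproof}

We interleave the sequences greedily, in the manner of~\cite{css}. Let $m=T(2\nu,g+1)$ and $h=R(m)+1$. A union $Q$ of prefixes of $C_1,\dots,C_\nu$ is \emph{good} if there are no indices $i,j$ and $h$-sets $X\subseteq C_i\cap Q$ and $Y\subseteq C_j\setminus Q$ with $X\To Y$. The empty set is good.

\begin{claim}\label{cl:greedy}
Every good set $Q\ne V(L)$ can be extended by one vertex to a good set.
\end{claim}

\begin{claimproof}
Suppose not. Call $C_i$ \emph{unfinished} if $C_i\not\subseteq Q$. Adding to $Q$ the next vertex of an unfinished $C_i$ creates a forbidden pair $(X,Y)$. Since $Q$ is good, $X$ contains the added vertex, so $X\subseteq C_i$. Hence there is an unfinished $C_j$, and there are sets of size $R(m)$ in $C_i\cap Q$ and in $C_j\setminus Q$, with all arcs from the first to the second.

The map $i\mapsto j$ on unfinished sequences has a cycle. After renumbering, we have $1\leqslant p\leqslant\nu$ and sets $X_i\subseteq C_i\cap Q$ and $Y_i\subseteq C_i\setminus Q$ of size $R(m)$, for $1\leqslant i\leqslant p$, with $X_i\To Y_{i+1}$ (indices modulo $p$). The set $X_i$ precedes $Y_i$ in $C_i$, which has no $(g+1)$-jump. So Lemma~\ref{lem:ramsey} lets us shrink both sets to size $m$ in such a way that $Y_i\To X_i$. We obtain a chain of $2p$ disjoint sets
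\[
X_1\To Y_2\To X_2\To\dots\To Y_p\To X_p\To Y_1 ,
\]
which is just $X_1\To Y_1$ if $p=1$. As $m\geqslant T(2p,g+1)$, Lemma~\ref{lem:chain} gives a $(g+1)$-jump in $C_1$, a contradiction.
\end{claimproof}

By Claim~\ref{cl:greedy}, there is an ordering of $V(L)$ whose prefixes are all good. By the pigeonhole principle, it has no $b$-jump for $b=\nu h$.
\end{proof}

\subsection{Sweeping a Tight Linkage}\label{sec:sweep}

Let $L$ be a linkage. Assign each vertex of $\cl(L)\setminus V(L)$ to one arc of $L$ whose pool contains it, chosen arbitrarily. For an arc $e$ of $L$, let $K(e)$ consist of the two ends of $e$ and the vertices assigned to $e$. The sets $K(e)$ cover $\cl(L)$. A set $B\subseteq V$ \emph{splits} $e$ if $K(e)$ meets both $B$ and $V\setminus B$.

\begin{definition}[Sweep]
A \emph{sweep of $L$ of width $\theta$} is a chain $\emptyset=B_0\subsetneq B_1\subsetneq\dots\subsetneq B_p=V$ such that each $B_{t+1}\setminus B_t$ contains at most one vertex of $L$, and each $B_t$ splits at most $\theta$ arcs of $L$.
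\end{definition}

\begin{theorem}\label{thm:sweep}
There is a constant $\theta$ such that, given a saturated digraph, one can compute in polynomial time a family $\mathcal B$ of vertex sets with the following property: every tight linkage has a sweep of width $\theta$ all of whose sets are in $\mathcal B$.
\end{theorem}

\begin{proof}
Let $b$ be the constant of Lemma~\ref{lem:order}, and put $c=T(3,b)\geqslant b$ and $\sigma=c(\mu+\gamma)$. The family $\mathcal B$ consists of $V$ and of all sets
\[
\bigl(S\cup N_c^+(S)\bigr)\setminus E\qquad\text{with } S,E\subseteq V,\quad |S|\leqslant\sigma,\quad |E|\leqslant b\tbinom{\sigma}{c}.
\]
It can be listed in polynomial time.

Let $L$ be a tight linkage and $O=V\setminus V(L)$. Order $V(L)$ as in Lemma~\ref{lem:order}. For $0\leqslant t\leqslant|V(L)|$, let $Q_t$ be the set of the first $t$ vertices, and put
\[
B_t=Q_t\cup\bigl(N_c^+(Q_t)\cap O\bigr).
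\]
If the last of these sets is not $V$, append $V$. This is a strictly increasing chain from $\emptyset$ to $V$, and each step adds at most one vertex of $L$. The set $V$ is in $\mathcal B$ and splits no arc.

Now fix $t\leqslant|V(L)|$, and write $B=B_t$, $Q=Q_t$ and $\bar Q=V(L)\setminus Q$. By the choice of the ordering,
\begin{equation}\label{eq:cut}
\text{there are no $b$-sets $X\subseteq Q$ and $Y\subseteq\bar Q$ with $X\To Y$.}
\end{equation}
Apply Lemma~\ref{lem:rep} to $Q$ for in-neighbors and to $\bar Q$ for out-neighbors. Call the resulting sets $S^-\subseteq Q$ and $S^+\subseteq\bar Q$. A vertex of $O$ has at least $c$ in-neighbors in $Q$ if and only if it has at least $c$ in $S^-$.

\begin{claim}\label{cl:family}
$B\in\mathcal B$.
\end{claim}

\begin{claimproof}
Apply Lemma~\ref{lem:dom} to $Q$, remove the set obtained, and repeat on the remainder, $c$ times in all. Let $S$ be the union of $S^-$ and these $c$ disjoint sets. Then $|S|\leqslant\sigma$ and $Q\subseteq S\cup N_c^+(S)$. Since $S^-\subseteq S\subseteq Q$, we also have $N_c^+(S)\cap O=B\cap O$. Thus $B=(S\cup N_c^+(S))\setminus E$, where $E=N_c^+(S)\cap\bar Q$. By~\eqref{eq:cut}, each $c$-subset of $S$ has fewer than $b$ common out-neighbors in $\bar Q$. Hence $|E|\leqslant b\binom{\sigma}{c}$.
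\end{claimproof}

\begin{claim}\label{cl:cross}
At most $2k(\rho+3)R(b)$ arcs of $L$ have one end in $Q$ and the other in $\bar Q$.
\end{claim}

\begin{claimproof}
Along a path, such arcs alternate in direction. So it suffices to show that no path has $(\rho+3)R(b)$ arcs from $\bar Q$ to $Q$. Suppose that one does. These arcs are vertex-disjoint. List them as $x_1y_1,x_2y_2,\dots$ in path order, and divide them into $\rho+3$ consecutive groups of size $R(b)$.

Apply Lemma~\ref{lem:ramsey} to the tails of the first group and the heads of the last group. By~\eqref{eq:cut}, the outcome is a $b$-jump in the path, which contains a $g$-jump. Now take any of the $\rho+1$ other groups. It has at least $2b$ arcs. There is an arc from one of its first $b$ tails to one of its last $b$ heads, since otherwise these heads and tails would violate~\eqref{eq:cut}. This arc is a shortcut. We have found $\rho+1$ disjoint shortcuts between the two sides of a $g$-jump, contradicting Lemma~\ref{lem:shortcut}.
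\end{claimproof}

\begin{claim}\label{cl:pending}
$B$ splits at most $2c\mu+c\binom{c\mu}{c}^2$ arcs of $L$ with both ends in $Q$ or both ends in $\bar Q$.
\end{claim}

\begin{claimproof}
Let $xy$ be a split arc with $x,y\in Q$. Some vertex $v\in O\setminus B$ is assigned to it. Then $x\to v$, and $v$ has fewer than $c$ in-neighbors in $Q$, so $x\in S^-$. There are at most $c\mu$ such arcs.

Let $xy$ be a split arc with $x,y\in\bar Q$. Some vertex $v\in O\cap B$ is assigned to it. At most $c\mu$ arcs have $y\in S^+$, so suppose that $y\notin S^+$. As $v\to y$, the vertex $v$ has at least $c$ out-neighbors in $S^+$. As $v\in B$, it has at least $c$ in-neighbors in $S^-$. So $X\To\{v\}\To Y$ for some $c$-sets $X\subseteq S^-$ and $Y\subseteq S^+$. For given $X$ and $Y$, fewer than $c=T(3,b)$ vertices of $O$ have this property, by Lemma~\ref{lem:chain} and~\eqref{eq:cut}. Distinct arcs give distinct vertices $v$, and the bound follows.
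\end{claimproof}

We take for $\theta$ the sum of the bounds in Claims~\ref{cl:cross} and~\ref{cl:pending}.
\end{proof}

\subsection{The Algorithm}

The algorithm follows a sweep. It remembers the split arcs and the ends of the path fragments built so far.

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Weights are nonnegative, so by Theorem~\ref{thm:saturation} we may assume that the digraph is saturated. By Remark~\ref{rem:closure}, it is enough to find a linkage $L$ that maximizes $w(\cl(L))$. Let $\mathcal B$ and $\theta$ be given by Theorem~\ref{thm:sweep}.

A \emph{linear forest} is a set of arcs that forms vertex-disjoint paths. Its \emph{signature} is the set of pairs (first vertex, last vertex) of these paths. A \emph{state} is a triple $(B,F,\Sigma)$, where $B\in\mathcal B$, $F$ is a set of at most $\theta$ arcs, and $\Sigma$ is a set of at most $\theta+k$ ordered pairs of vertices. There is a \emph{transition} from $(B,F,\Sigma)$ to $(B',F',\Sigma')$ if the following conditions hold, where $A=F'\setminus F$.
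\begin{enumerate}
\item $B\subsetneq B'$ and $V(F)\subseteq B'\cup V(F')$.
\item $V(A)\cap B=\emptyset$, and every vertex of $V(A)\cap V(F)$ occurs in a pair of $\Sigma$.
\item The arcs of $A$, together with one new arc for each pair of $\Sigma$, form a linear forest with signature $\Sigma'$. In particular, no two of these arcs are parallel.
\end{enumerate}
The \emph{gain} of the transition is the weight of $(B'\setminus B)\cap\cl(F\cup F')$. A \emph{route} is a sequence of transitions from $(\emptyset,\emptyset,\emptyset)$ to $(V,\emptyset,\{(s_1,t_1),\dots,(s_k,t_k)\})$. Its gain is the sum of the gains of its transitions.

\begin{claim}\label{cl:sound}
The union of the sets $F$ along a route is the arc set of a linkage $L$, and the gain of the route is at most $w(\cl(L))$.
\end{claim}

\begin{claimproof}
Let $H$ be the union of the arc sets up to and including a state $(B,F,\Sigma)$ of the route. We show by induction that $H$ is a linear forest with signature $\Sigma$ and that $V(H)\subseteq B\cup V(F)$. This is true initially. Consider the next transition. By Condition~2, a vertex of $V(A)\cap V(H)$ is not in $B$, so it is in $V(F)$, and so it is an end of a path of $H$. We may therefore substitute the paths of $H$ for the pairs of $\Sigma$ in Condition~3. This shows that $H\cup A$ is a linear forest with signature $\Sigma'$. Its vertices lie in $B'\cup V(F')$ by Condition~1.

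At the last state, $H$ is the arc set of a linkage $L$. The sets $B'\setminus B$ of different transitions are disjoint, so each vertex of $\cl(L)$ is counted at most once. No other vertex is counted.
\end{claimproof}

\begin{claim}\label{cl:complete}
For every tight linkage $L$, there is a route with gain at least $w(\cl(L))$.
\end{claim}

\begin{claimproof}
Take a sweep $B_0,\dots,B_p$ of $L$ from Theorem~\ref{thm:sweep}. Let $F_t$ be the set of arcs of $L$ split by $B_t$. Let $H_t\supseteq F_t$ be the set of arcs $e$ of $L$ with $K(e)\cap B_t\ne\emptyset$, and let $\Sigma_t$ be the signature of $H_t$.

Suppose that an end $z$ of a path of $H_t$ is not a terminal. Then $z$ is incident with an arc of $L$ outside $H_t$, so $z\notin B_t$, and the arc of $H_t$ at $z$ is split. Hence the paths of $H_t$ have at most $2\theta+2k$ ends, and $(B_t,F_t,\Sigma_t)$ is a state. For $t=0$ and $t=p$ we get the first and the last state of a route.

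Each $K(e)$ contains two vertices of $L$, so
\begin{equation}\label{eq:two}
K(e)\not\subseteq B_{t+1}\setminus B_t\quad\text{for every arc $e$ of $L$.}
\end{equation}
It follows that $A=F_{t+1}\setminus F_t$ equals $H_{t+1}\setminus H_t$, which gives Condition~3. The arcs of $A$ are not in $H_t$, so their ends avoid $B_t$. A vertex incident with an arc of $A$ and an arc of $H_t$ is an end of a path of $H_t$. This gives Condition~2. An arc $e\in F_t\setminus F_{t+1}$ has $K(e)\subseteq B_{t+1}$, which gives Condition~1.

Finally, let $v\in\cl(L)$, say $v\in K(e)$ and $v\in B_{t+1}\setminus B_t$. By~\eqref{eq:two}, we have $e\in F_t\cup F_{t+1}$. So $v$ is counted in the gain of this transition.
\end{claimproof}

The states and transitions form a digraph of polynomial size, which is acyclic by Condition~1. So we can find a route of maximum gain, or see that there is no route, in polynomial time. If a linkage exists, then a smallest one among those maximizing $w(\cl(L))$ is tight. By the two claims, a route exists exactly when a linkage does, and a route of maximum gain yields a linkage that maximizes $w(\cl(L))$.
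\end{proof}

It remains to pass from linkages to cycles. Here a few vertices may have arbitrary adjacencies.

\begin{corollary}\label{cor:near}
For every fixed $k$, the following problem can be solved in polynomial time. The input is a digraph $G$ that becomes semicomplete after deleting at most $k$ vertices, nonnegative integer vertex weights, and a set $F$ of at most $k$ arcs. The output is a cycle of maximum weight among those containing $F$, if there is one.
\end{corollary}

\begin{proof}
Find the vertices to be deleted by brute force, and try every choice of one vertex of the cycle. Let $W$ consist of all these vertices and $V(F)$. Then $|W|\leqslant3k+1$ and $G-W$ is semicomplete.

A cycle that meets $W$ is a cyclic sequence of vertices of $W$ and of at most $|W|$ maximal subpaths in $G-W$. Its \emph{pattern} is this sequence with each subpath replaced by its pair of ends, or by its only vertex. Enumerate the polynomially many possible patterns. Keep those in which all listed vertices are distinct, consecutive items are joined by arcs of $G$, and these arcs include $F$.

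For each such pattern, delete from $G-W$ the vertices that stand for one-vertex subpaths. The cycles with this pattern correspond to the linkages joining its pairs of ends in the remaining semicomplete digraph. The weights of corresponding cycles and linkages differ by an amount that depends only on the pattern. So Theorem~\ref{thm:main2} finds the best cycle for each pattern (a pattern with no pair is already a cycle), and we return the best of these.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Apply Corollary~\ref{cor:near} with unit weights, and check whether a cycle with $n$ vertices is returned.
\end{proof}

\begin{remark}
One can also forbid $k$ arcs in Theorem~\ref{thm:main1}. After these arcs are removed, deleting their tails leaves a semicomplete digraph, so Corollary~\ref{cor:near} still applies.
\end{remark}

\section{Conclusion}

Completing Hamiltonian-linked sets into cliques reduces \textsc{Max $k$-Linkage} on semicomplete digraphs to a dynamic program of polynomial size, for each fixed $k$. This gives polynomial algorithms for Hamiltonian cycles through $k$ prescribed arcs and for longest $(x,y)$-paths. Two questions remain.
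\begin{itemize}
\item Because Lemma~\ref{lem:chain} iterates Ramsey's theorem, our bound on the degree of the polynomial is of tower type in $k$, and it is impractical even for $k=1$. Can the running time be reduced to $n^{k^{O(1)}}$?
\item Does Theorem~\ref{thm:main2} hold for digraphs of bounded independence number? The unweighted undirected analogue is known~\cite{fomin}. Our proof relies on Lemma~\ref{lem:insert}, which fails as soon as two vertices may be nonadjacent.
\end{itemize}

\appendix

\section{Proof of Lemma~\ref{lem:dom}}\label{sec:dom}

The use of VC-dimension to bound domination in tournaments is due to Alon \emph{et~al.}~\cite{abkkw}. Chudnovsky \emph{et~al.}~\cite{cklst} applied it to tournaments with a forbidden subtournament. We check that saturation can play the same role.

\begin{proof}[Proof of Lemma~\ref{lem:dom}]
We may assume that $U\neq\emptyset$. Let $\mathcal N=\{N^-[v]\cap U: v\in U\}$ and $d=2R(g)+2g$.

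\begin{claim}
The VC-dimension of $\mathcal N$ is less than $d$.
\end{claim}

\begin{claimproof}
Suppose that $\mathcal N$ shatters a set $A\subseteq U$ of size $d$. By Lemma~\ref{lem:ramsey}, $A$ contains disjoint $g$-sets $X$ and $Y$ with $Y\To X$. For each $a\in A\setminus(X\cup Y)$, there is $z_a\in U$ with $N^-[z_a]\cap A=X\cup\{a\}$. The vertices $z_a$ are distinct, there are at least $2g$ of them, and none is in $Y$. Let $Z$ be a set of $g$ of them outside $X$. Then $X\To Z$. There is no arc from $Y$ to $Z$, so $Z\To Y$. Thus $X\cup Z\cup Y$ is a thick triangle that is not a clique, a contradiction.
\end{claimproof}

Apply Lemma~\ref{lem:fr} to a spanning tournament of the subdigraph induced by $U$. Under the resulting distribution, every member of $\mathcal N$ has probability at least $1/2$. By Theorem~\ref{thm:net}, some set $S'\subseteq U$ of size at most $f(d)$ meets every member of $\mathcal N$. So every vertex of $U\setminus S'$ has an in-neighbor in $S'$. The reversed digraph is also saturated, and gives a corresponding set $S''$ for out-neighbors. Take $S=S'\cup S''$ and $\gamma=2f(d)$.
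\end{proof}

\end{document}
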